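\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{tm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Connectedness and stability for Chow varieties of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a nonsingular complex projective threefold, and let
$\beta\in H_2(X,\Z)$. The Chow variety $\Ch_\beta(X)$ parameterizes the
effective $1$-cycles of class $\beta$. No condition is placed on the genera,
singularities, or multiplicities of the curves. The variety $\Ch_\beta(X)$ is
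projective, and usually has many irreducible components. We study its classical
topology.

Suppose $X$ is Fano, with $\mathrm{Pic}(X)=\Z H$ and $-K_X=\iota H$ for
$\iota=2$ or $3$. Then $X$ is a quadric or a del Pezzo threefold $V_n$ of
degree $n=H^3\leq 5$, see [IP]. For example, $V_2$ is a quartic double solid
and $V_3$ is a cubic in $\PP^4$. Let $\Ch_d(X)$ denote the Chow variety of
cycles of $H$-degree $d$, and let $J(X)$ be the intermediate Jacobian. Adding a
fixed line embeds $\Ch_d(X)$ in $\Ch_{d+1}(X)$.

\begin{tm}\label{main}
Let $X$ be a Fano threefold of Picard number $1$ and index $2$ or $3$.
\begin{enumerate}
\item[(i)] $\Ch_d(X)$ is connected for every $d$.
\item[(ii)] For each $i$ and all sufficiently large $d$, the map
$$H_i(\Ch_d(X),\Z)\to H_i(\Ch_{d+1}(X),\Z)$$
is an isomorphism, and both groups are isomorphic to
$$H_i\big(J(X)\times K(\Z,2)\times K(\Z,4),\Z\big).$$
\end{enumerate}
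\end{tm}

\noindent
Part (ii) is a homological counterpart, in codimension $2$, of Abel's
description of the high symmetric powers of a curve as projective bundles over
the Jacobian.

\begin{cor}
For a nonsingular cubic threefold $X$, the Poincar\'e polynomials of
$\Ch_d(X)$ converge coefficientwise to
$$\frac{(1+t)^{10}}{(1-t^2)(1-t^4)}.$$
\end{cor}

The problem of whether Chow varieties of finite degree approximate their
limit goes back to Lawson [La], who computed the limit for $\PP^n$. The limits
for other varieties define Lawson homology [F], which was calculated for
rationally connected threefolds by Voineagu [V]. Stability for $\PP^n$ is the
main assertion of [Hu]. The argument there depends on linear suspension, and
we do not use it. Unstable classes for $\PP^3$ are constructed in [CH]. We
know of no earlier stability theorem for $1$-cycles on a threefold other than
$\PP^3$.

For the quadric, part (i) is a consequence of the Borel group action, as in
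[Hi]. In general, it is deduced from a result valid for all Fano threefolds.

\begin{tm}\label{rat}
Let $X$ be any nonsingular Fano threefold. Every connected component of
$\Ch_\beta(X)$ contains a sum of rational curves, each of anticanonical degree
at most $4$.
\end{tm}

\noindent
These rational curves form a bounded family. Hence:

\begin{cor}
For every nonsingular Fano threefold, the monoid of connected components of
$\coprod_\beta \Ch_\beta(X)$ is finitely generated.
\end{cor}

\noindent
Tian and Zong [TZ] proved that rational curves generate the group of
$1$-cycles modulo rational equivalence on a rationally connected variety.
Koll\'ar and Tian [KT] realize algebraic equivalences by deformations after
auxiliary curves are added. In Theorem \ref{rat}, there are neither negative
coefficients nor auxiliary curves.

\bigskip

Part (ii) of Theorem \ref{main} rests on the following vanishing theorem.

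\begin{tm}\label{van}
Let $X$ be a nonsingular projective threefold, and let $S\subset X$ be an
irreducible ample surface with a singular point. Let
$T_\beta\subset\Ch_\beta(X)$ be the open set of cycles with no component in
$S$. For every field $\Lambda$,
$$H^i_c(T_\beta,\Lambda)=0 \quad\text{if}\quad
-\big(K_X+\tfrac32 S\big)\cdot\beta\ \geq\ 3\cdot 2^i.$$
\end{tm}

The proofs exploit the fact that the expected dimension $-K_X\cdot\beta$ of
a space of maps to a threefold does not depend on the genus. In an
unobstructed model, losing genus at a point of multiplicity $m$ is a condition
of codimension at least $2m-3$, but can be forced by $m$ equations. The
difference yields a bound on local cohomology (Section \ref{poles}). The bound
survives cutting by arbitrary equations, so a general projection transfers it
to $X$ (Section \ref{maps}). A scaling flow is used to pass from maps to
cycles (Section \ref{cycles}). The method does not prove stability for Fano
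threefolds of index $1$.

\section{The depth of constructible complexes}\label{depth}

Fix a field $\Lambda$. We consider bounded below complexes of sheaves of
$\Lambda$-vector spaces on a variety or analytic space, constructible for a
Whitney stratification. Let $i_Z$ denote the inclusion of a stratum $Z$. For a
locally closed set $A$, the constant sheaf on $A$ extended by zero is written
$\Lambda_A$.

Let $D^{\geq k}$ be the class of complexes with no cohomology sheaves in
degrees less than $k$. Let $P^{\geq n}$ be the class of complexes $K$
satisfying
$$\mathcal H^i(i_Z^!K)=0\quad\text{for } i<n-\dim Z$$
on all strata. Note $D^{\geq0}\subset P^{\geq0}$. Two standard properties of
the perverse $t$-structure are required, see [BBD, \S4] and [MS]:
\begin{enumerate}
\item[(a)] Restriction to the zero locus of one function takes $P^{\geq n}$ to
$P^{\geq n-1}$. Smooth pull-back of relative dimension $r$ takes $P^{\geq n}$
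to $P^{\geq n+r}$.
\item[(b)] $Rf_!$ preserves $P^{\geq n}$ if $f$ is an affine morphism of
varieties, or the inclusion of the nonvanishing locus of a holomorphic
function.
\end{enumerate}

Define $\DD(n,k)$ by the weaker condition
$$\mathcal H^i(i_Z^!K)=0\quad\text{for } i<\min(k,\,n-\dim Z).$$
This is a truncation of the rectified homological depth of [HL]. Related
analogues of Serre's conditions are studied in [X]. The condition is local and
is unchanged by refining the stratification. It is preserved by extensions, by
direct summands, and by derived invariants under a finite group. If $f$ is
finite, then $K\in\DD(n,k)$ if and only if $f_*K\in\DD(n,k)$.

\begin{lm}\label{formal}
A complex $K$ lies in $\DD(n,k)$ if and only if there is a triangle
$$K'\to K\to K'',\qquad K'\in D^{\geq k},\quad K''\in P^{\geq n}.$$
Consequently, restriction to the zero locus of any $r$ functions takes
$\DD(n,k)$ to $\DD(n-r,k)$, and $Rf_!$ preserves $\DD(n,k)$ for affine $f$.
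\end{lm}

\begin{proof}
Both $D^{\geq k}$ and $P^{\geq n}$ are contained in $\DD(n,k)$. Conversely,
let $i$ be the inclusion of the union of the strata of dimension at most
$n-k$, and let $j$ be the inclusion of the complement. Take $K'=i_*i^!K$ and
$K''=Rj_*j^*K$. The last claims follow from (a) and (b), because restriction
and $Rf_!$ preserve $D^{\geq k}$.
\end{proof}

\begin{lm}\label{gain}
Let $K\in\DD(n,k)$ near a point $u$. Suppose $h_1,\ldots,h_m$ are holomorphic
functions vanishing at $u$, and the stalks of $K$ are zero on their common
zero locus. Then
$$H^i(i_u^!K)=0\quad\text{for } i<\min(k+1,\,n-m+1).$$
\end{lm}

\begin{proof}
Let $j$ be the inclusion of the complement of the zero locus. Lemma
\ref{formal} gives a triangle $j_!j^*K'\to K\to j_!j^*K''$. The first term
lies in $D^{\geq k}$ and has zero stalk at $u$. Its $k$th cohomology sheaf
therefore has no sections supported at $u$, so its costalk lies in
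$D^{\geq k+1}$. The third term lies in $P^{\geq n-m+1}$, by (b) and the
\v{C}ech resolution for the $m$ open sets $\{h_a\neq0\}$.
\end{proof}

For a map $f$ from a Deligne--Mumford stack to a variety, $Rf_!\Lambda$ is
defined by first taking the derived direct image on the coarse space. For a
quotient $[V/G]$ by a finite group, it is the complex of derived
$G$-invariants of the corresponding complex for $V$.

\section{The spaces of curves with poles}\label{poles}

In Sections \ref{poles}--\ref{cycles}, curves may be disconnected, and are
indexed by $\chi=\chi(\OO_C)$. Stable maps are required to be nonconstant on
every connected component.

Fix $d\geq1$ and $\chi\leq d$. Let $b=2d-2\chi$, and choose $N>(d+1)b$. Let
$U_r$ be the moduli space of the following data:
\begin{enumerate}
\item[(i)] a nonsingular projective curve $C$ with $\chi(\OO_C)=\chi$;
\item[(ii)] a finite map $x:C\to\PP^1$ of degree $d$ with distinct, labelled
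poles $p_1,\ldots,p_d$;
\item[(iii)] functions $y_1,\ldots,y_r\in H^0(C,\OO(ND))$, where
$D=\sum p_i$.
\end{enumerate}
Every component of $C$ contains a pole, so the data have no automorphisms. The
genus $g$ of a component satisfies $2g-2\leq b$. Hence
\begin{equation}\label{hone}
H^1(C,\OO(ND-E))=0\quad\text{for $E$ effective of degree at most } db.
\end{equation}
The Hurwitz space of the data (i) and (ii) is nonsingular of pure dimension
$b$, and $U_r$ is a vector bundle over it of rank $r(Nd+\chi)$. We write
$F=(x,y_1,\ldots,y_r)$.

Let $\br$ be the monic polynomial of degree $b$ defining the branch divisor of
$x$. Recording $\br$ and the coefficients of $x^N,\ldots,x^0$ in the expansion
of each $y_a$ at each $p_i$ gives a quasi-finite morphism
$$\phi:U_r\to\CC^b\times\CC^{rd(N+1)}.$$
Let $\ov U_r$ be the normalization of the target in $U_r$. It is a normal
affine variety, finite over the target. By Zariski's Main Theorem, it contains
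$U_r$ as a dense open set.

We first attach a curve to each $u\in\ov U_r$. Let $\Theta\subset\CC$ be any
finite set containing the roots of $\br(u)$, and choose small disjoint closed
discs $\Delta_t$ centered at $t\in\Theta$. Let $\Omega$ be a small connected
neighborhood of $u$. By normality, $\Omega\cap U_r$ is connected. Over the
complement of the discs, the curves $C_v$ for $v\in\Omega\cap U_r$ are
unramified covers with a labelled fiber. They are therefore canonically
identified there. Completing this cover with branching only over $\Theta$, we
obtain a nonsingular curve $x:C_u\to\PP^1$. The construction is compatible
with shrinking the discs and $\Omega$.

\begin{lm}\label{conv}
As $v\to u$, each function $y=y_a$ on $C_v$ converges, locally uniformly away
from $x^{-1}(\Theta\cup\infty)$, to an element of $H^0(C_u,\OO(ND))$.
\end{lm}

\begin{proof}
Let $v_\nu\to u$, let $\rho$ be large, and let $M_\nu$ be the maximum of
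$|y_\nu|$ on $\{|x|\leq\rho\}$. By the maximum principle, it is attained on
$\{|x|=\rho\}$, and $|y_\nu|\leq M_\nu|x/\rho|^N$ on $\{|x|\geq\rho\}$.

Suppose $M_\nu\to\infty$ along a subsequence. A further subsequence of
$y_\nu/M_\nu$ then converges to a nonzero function, which is bounded near
$x^{-1}(\Theta)$ and so extends to $C_u$. Its polar parts and constant terms
at all the $p_i$ vanish, since $\phi(v_\nu)$ is bounded. This is impossible.
Thus $M_\nu$ is bounded. Every subsequential limit of $y_\nu$ lies in
$H^0(C_u,\OO(ND))$, and is determined by $\phi(u)$.
\end{proof}

Denote the limit of $F_v$ by $F_u$. A connected component $\Sigma$ of
$x^{-1}(\Delta_t)\subset C_v$ will be called a {\em cluster}. Its boundary
circles surround points $q_1,\ldots,q_n\in C_u$ over $t$. These points and the
genus $g(\Sigma)$ are independent of $v$, since the surfaces
$x^{-1}(\Delta_t)$ form a fiber bundle over $\Omega\cap U_r$. A cluster which
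is not a disc will be called a {\em pinch}. For a pinch $\alpha$ over
$t_\alpha$, let $\delta_\alpha=g(\Sigma)+n-1\geq1$. The Riemann--Hurwitz
formula gives
\begin{equation}\label{rh}
\chi(\OO_{C_u})=\chi+\sum_\alpha\delta_\alpha,\qquad
\br(u)=\br(C_u)\cdot\prod_\alpha(x-t_\alpha)^{2\delta_\alpha}.
\end{equation}

The function $\prod_i(y_a-y_a(q_i))$ is small on $\partial\Sigma$, hence on
$\Sigma$. Since $\Sigma$ is connected, $F_u$ takes the same value $P$ at all
the $q_i$. Moreover, $F_v(\Sigma)$ lies in any given neighborhood of $P$ once
the disc and $\Omega$ are small enough.

Given $v_\nu\to u$, pass to a subsequence for which the covers
$C_{v_\nu}\to\PP^1$ converge to a stable map. Then $C_u$ is the normalization
of the union of the noncontracted components. The pinches correspond to the
connected components of the union of the nodes and the contracted components:
by stability, the smoothing of such a locus is never a disc. If there is no
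pinch, the stable limit is $C_u$, and $v_\nu$ converges in $U_r$ by Lemma
\ref{conv}. Therefore, {\em every point of $\ov U_r\setminus U_r$ has a
pinch}.

\begin{lm}\label{local}
Let $\Sigma$ be a cluster at $u$ with topological Euler characteristic
$e(\Sigma)$. Let $h$ be a holomorphic germ vanishing at $P$, such that
$h\circ F_u$ has finite order $\mu_i$ at each $q_i$. Let $m=\sum\mu_i$. After
shrinking the disc and $\Omega$, the following hold.
\begin{enumerate}
\item[(i)] On $\Sigma$, the function $h\circ F_v$ takes each value near $0$
exactly $m$ times and has $m-e(\Sigma)$ critical points, counted with
multiplicity.
\item[(ii)] Let $B_h(v)$ be the monic polynomial whose roots are the critical
values. Its nonleading coefficients extend holomorphically to $\Omega$ and
vanish at $u$.
\item[(iii)] For any germ $h'$ at $P$, the sum of $h'\circ F_v$ over the zeros
of $h\circ F_v$ in $\Sigma$ extends holomorphically to $\Omega$.
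\item[(iv)] If $h\circ F_v$ has $l$ distinct zeros in $\Sigma$, then $B_h(v)$
has order $m-l$ at $0$.
\end{enumerate}
\end{lm}

\begin{proof}
Choose the disc so that, on the corresponding discs in $C_u$, the function
$h\circ F_u$ has no zeros or critical points other than the $q_i$. Near
$\partial\Sigma$, the functions $h\circ F_v$ converge to $h\circ F_u$. Part
(i) follows from the argument principle and the Poincar\'e--Hopf theorem.

The functions in (ii) and (iii) are holomorphic and bounded on
$\Omega\cap U_r$. They extend by normality. Applying (i) to arbitrarily small
discs shows that the critical values tend to $0$ as $v\to u$. Finally, a zero
of order $a$ is a critical point of multiplicity $a-1$, which proves (iv).
\end{proof}

The {\em multiplicity} of a pinch is the number $m$ for a general affine linear
function $h$ vanishing at $P$. In this case $\mu_i$ is the least order of a
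coordinate of $F_u-P$ at $q_i$, so $m\leq d$. Since $e(\Sigma)\leq0$, the
polynomial $B_h$ has degree at least $m$. In particular, there is a critical
value near $0$, and $m\geq2$ by (i).

We now take $r=2$. Let $U=U_2$ and $\ov U=\ov U_2$. Their dimension is
$$n_0=b+2(Nd+\chi)=2d+2Nd,$$
independently of $\chi$.

\begin{lm}\label{codim}
The points of $\ov U$ with a pinch of multiplicity $m$ are contained in a
closed subvariety of codimension at least $2m-3$.
\end{lm}

\begin{proof}
There are finitely many possibilities for the number $s\leq b$ of pinches and
for their numerical invariants. Fix these, and let $\delta=\sum\delta_\alpha$.
By (\ref{rh}), the cover $C_u\to\PP^1$ and the values $t_\alpha$ depend on at
most $b-2\delta+s$ parameters. They determine the points $q_i$ of all the
pinches up to finitely many choices.

Each of $y_1,y_2$ is constant on the subscheme $E_\alpha=\sum\mu_iq_i$ of
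length $m_\alpha$ associated to the pinch $\alpha$. The $E_\alpha$ are
disjoint, of total degree at most $db$. The vanishing (\ref{hone}) also holds
for $C_u$. So each $y_a$ lies in a vector space of dimension
$$Nd+\chi+\delta-\sum_\alpha(m_\alpha-1).$$
The total number of parameters is at most $n_0-\sum_\alpha(2m_\alpha-3)$, and
every term in the last sum is positive. By (\ref{rh}), the parameters
determine $\phi(u)$ algebraically. As $\phi$ is finite on $\ov U$, the Lemma
follows.
\end{proof}

Let $a_k=3\cdot2^{k-1}-k-2$. Then $a_1=0$ and $a_{k+1}=2a_k+k+1$.

\begin{pr}\label{model}
For all $k\geq1$, the sheaf $\Lambda_U$ on $\ov U$ lies in $\DD(n_0-a_k,k)$.
\end{pr}

\begin{proof}
The case $k=1$ holds because $\Lambda_U$ has no local sections with nowhere
dense support. Assume the result for $k$. Choose a stratification for which
$U$ is a union of strata, and let $Z$ be a stratum of codimension $c$. We must
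prove
\begin{equation}\label{goal}
\mathcal H^i(i_Z^!\Lambda_U)=0\quad\text{for } i<\min(k+1,\,c-a_{k+1}).
\end{equation}
If $Z\subset U$, this follows from the nonsingularity of $U$. If
$c\leq2a_k+2k+1$, then $c-a_{k+1}\leq\min(k,c-a_k)$, and the inductive
hypothesis applies.

Suppose $Z\cap U=\emptyset$ and $c\geq2a_k+2k+2$. A general point $u\in Z$ has
a pinch, whose multiplicity satisfies $m\leq(c+3)/2$ by Lemma \ref{codim}.
Take $h$ general affine linear, and consider the coefficients of $B_h$ in
degrees $0,\ldots,m-1$. By Lemma \ref{local}, these $m$ functions vanish at
$u$ and have no common zero in $\Omega\cap U$.

The restriction of $\Lambda_U$ to a normal slice to $Z$ at $u$ lies in
$\DD(c-a_k,k)$ by Lemma \ref{formal}. Its costalk at $u$ is
$(i_Z^!\Lambda_U)_u$. Since
$$c-a_k-m+1\ \geq\ \frac{c-1}{2}-a_k\ >\ k,$$
Lemma \ref{gain} shows that this costalk vanishes in degrees at most $k$.
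Hence (\ref{goal}) holds.
\end{proof}

\section{Vanishing for maps}\label{maps}

Let $X$ and $S$ be as in Theorem \ref{van}. Let $\ov\M_\chi$ be the proper
Deligne--Mumford stack of stable maps to $X$ of class $\beta$ with
$\chi(\OO_C)=\chi$. Let $\M_\chi$ be the open substack where the domain is
nonsingular, and let
$$c:\ov\M_\chi\to\Ch_\beta(X)$$
be the cycle map. The part of a space lying over $B\subset\Ch_\beta(X)$ is
indicated by $|_B$.

\begin{pr}\label{vanmaps}
If $-(K_X+\frac32S)\cdot\beta\geq3\cdot2^i$, then
$H^i_c(\M_\chi|_{T_\beta},\Lambda)=0$ for every $\chi$.
\end{pr}

\begin{proof}
Let $k=i+1$ and $n=-K_X\cdot\beta-\lfloor\frac32S\cdot\beta\rfloor-a_k$. The
hypothesis implies $n\geq k$. So it is enough to prove that
$R\Gamma_c(\M_\chi|_{T_\beta},\Lambda)$, a complex on a point, lies in
$\DD(n,k)$.

\medskip\noindent{\em Step 1: Contact with $S$.}
Let $o\in S$ be a singular point. By Bertini's Theorem, there is a very ample
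divisor cutting $S$ in an irreducible curve $\Gamma$ through $o$. The three
varieties
$$S_0=S\setminus\Gamma,\qquad S_1=\Gamma\setminus\{o\},\qquad S_2=\{o\}$$
are affine. For a sequence $\tau=(m_j,e_j)_{1\leq j\leq s}$, let $\M_\tau$ be
the stack of maps $f$ in $\M_\chi|_{T_\beta}$ with distinct marked points
$r_j$ satisfying
\begin{equation}\label{contact}
f^*S=\sum_j m_jr_j,\qquad f(r_j)\in S_{e_j}.
\end{equation}
Here $m_j\geq1$. If $e_j=2$, then $m_j\geq2$, since $S$ is singular at $o$.
Therefore
\begin{equation}\label{loss}
\sum_j(m_j-1+e_j)\ \leq\ \tfrac32\,S\cdot\beta.
\end{equation}
The stack $\M_\chi|_{T_\beta}$ has a finite stratification by quotients of the
$\M_\tau$ by finite groups. The target of the evaluation map
$$\ev:\M_\tau\to Q=\prod_jS_{e_j}$$
is affine. By Lemma \ref{formal}, it suffices to prove
$R\ev_!\Lambda\in\DD(n,k)$. The question is local on $Q$.

\medskip\noindent{\em Step 2: Affine coordinates.}
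Choose $q$ so that $\OO(qS)$ is very ample and generates $2$-jets. Embed
$X\subset\PP^M$ by $|qS|$, and let $d=qS\cdot\beta$. Let $Z_1$ be the linear
form with divisor $qS$. Given a point of $Q$, choose a linear form $Z_0$ which
is nonzero at the corresponding $s$ points of $S$. Let $Q'\subset Q$ be the
affine open set where this remains true.

For maps lying over $Q'$, the function $x=Z_1/Z_0$ is finite of degree $d$.
Its branch divisor has multiplicity exactly $d-s$ at $0$. The effective
divisors of degree $b$ on $\PP^1$ with this property form an affine space $E$.
By Lemma \ref{formal}, we may replace $\ev$ by the map to $Q'\times E$, and
then work locally on $E$. After adding a multiple of $Z_1$ to $Z_0$, we may
thus restrict to the affine open set $E'$ of divisors not containing $\infty$.

Labelling the poles of $x$ gives a $\mathfrak S_d$-torsor $V$ over the
resulting open substack of $\M_\tau$. The remaining coordinates $Z_a/Z_0$ have
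at most simple poles, and define a morphism $V\to U_{M-1}$. Together with
$\ev$, the map $\phi$ gives a quasi-finite morphism of varieties
$$\Phi:V\to Y=Q'\times E'\times\CC^{2d(M-1)}.$$
Applying Lemma \ref{formal} again, we are reduced to proving
$\Phi_!\Lambda\in\DD(n,k)$ near a given point $w\in Y$.

\medskip\noindent{\em Step 3: A general projection.}
By Section \ref{poles}, each sequence in $V$ whose image tends to $w$ has a
subsequence converging to one of finitely many {\em limit maps}
$$f_0:C_0\to X.$$
We regard the pinches, their genera, and the labelled points as part of the
data of $f_0$. The map $f_0$ has class $\beta$. The description by stable
limits shows that $f_0$ and its pinches do not depend on the coordinates.

Since the limiting branch divisor lies in $E$, no nonzero branch point
approaches $0$. The inverse image of a small disc about $x=0$ is therefore a
union of $s$ discs. Hence $f_0$ satisfies (\ref{contact}), and no $r_j$ belongs
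to a pinch.

Let $\psi:X\to\PP^3$ be a general linear projection. It is finite, and its
ramification divisor $R$ satisfies
$$R\cdot\beta=4d+K_X\cdot\beta.$$
For each of the limit maps $f_0$:
\begin{enumerate}
\item[(a)] $\psi$ is \'etale at the images of the pinches and of the $r_j$;
\item[(b)] $f_0^*R$ is reduced, and at the image of each of its points $\psi$
is a fold $(z_1,z_2,z_3)\mapsto(z_1,z_2,z_3^2)$.
\end{enumerate}
Both claims follow by counting dimensions. At a point of $X$, the singular
$2$-jets have codimension $1$. Those which are not folds, or whose critical
divisor is tangent to a given direction, have codimension at least $2$.

Next, choose general affine coordinates $(x',y_1',y_2')$ on $\PP^3$. On each
$C_0$, the function $x'$ has $d$ simple poles, distinct from the points in (a)
and (b). The locus in $V$ where $x'$ has $d$ simple poles is Zariski open, and
contains the inverse image of a neighborhood of $w$. Let $V'$ be the
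$\mathfrak S_d$-torsor over this locus which labels the poles of $x'$.
Composition with $\psi$ defines a morphism $V'\to U$.

By Zariski's Main Theorem, $V'$ is open and dense in a variety $\widehat V$
finite over $Y\times\ov U$. Both projections of $\widehat V$ have finite
fibers. Indeed, for a sequence in $V'$ converging in $\widehat V$, either
limiting coordinate determines the limit map up to finitely many choices (for
the second, because $\psi$ is finite). Conversely, by (\ref{rh}), the limit map
determines both coordinates up to finitely many choices.

The projection $\widehat V\to Y$ is proper near $w$: by the choice of
$(x',y_1',y_2')$, a sequence whose image tends to $w$ has bounded image in
$\ov U$. It therefore suffices to prove $\Lambda_{V'}\in\DD(n,k)$ near each
point $\hat u\in\widehat V$ over $w$. Let $u\in\ov U$ be the image of
$\hat u$. Choose small neighborhoods $\widehat\Omega$ of $\hat u$ and $\Omega$
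of $u$ for which $\widehat\Omega\to\Omega$ is finite.

\medskip\noindent{\em Step 4: Equations.}
Let $f_0$ be a limit map arising at $\hat u$. It is a lift of $F_u$ through
$\psi$. Define an analytic set $A(f_0)\subset\Omega$ by three groups of
equations.
\begin{enumerate}
\item[(i)] The coefficients of $(x')^N,\ldots,(x')^2$ in $y_1'$ and $y_2'$
vanish at all the poles. These $2d(N-1)$ equations say that $F_v$ is a map of
degree $d$ to $\PP^3$.

\item[(ii)] At each point of $f_0^*R$, let $h$ be the local function on
$\PP^3$ with $h\circ\psi=z_3^2$. Then $h\circ F_u$ has a double zero, so $B_h$
has degree $1$. We require its constant term to vanish. This holds exactly
when $h\circ F_v$ has a square root on the cluster, which is a disc. Away from
these discs, including on the pinches, $\psi$ is \'etale along $f_0$, and
$F_v$ has a unique lift near $f_0$. So these $4d+K_X\cdot\beta$ equations say
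that $F_v$ lifts to a map $f_v:C_v\to X$ near $f_0$. The lift is unique and
varies continuously.

\item[(iii)] Near $f_0(r_j)$, identify $X$ with $\PP^3$ by $\psi$, and let $h$
be an equation of $S$. The cluster at $r_j$ is a disc, so $B_h$ has degree
$m_j-1$. Its nonleading coefficients vanish exactly when $h\circ F_v$ has a
single zero there. Choose $e_j$ germs cutting out $S_{e_j}$ in $S$ as a set.
By Lemma \ref{local}(iii), $e_j$ further equations say that the single zero
maps to $S_{e_j}$.
\end{enumerate}
Here $\Theta$ has been enlarged so that all the points considered belong to
clusters. By Proposition \ref{model}, Lemma \ref{formal}, and (\ref{loss}),
\begin{equation}\label{cut}
\Lambda_{A(f_0)\cap U}\in\DD(n,k),
\end{equation}
since $n_0-2d(N-1)-(4d+K_X\cdot\beta)=-K_X\cdot\beta$.

The other conditions defining $V'$ are open, and the labellings extend
uniquely from $f_0$. Thus the lifts $f_v$ identify
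$\coprod_{f_0}(A(f_0)\cap U)$ with an open subset of $V'$. It contains
$\widehat\Omega\cap V'$ as an open subset, which is also closed since
$\widehat\Omega\to\Omega$ is proper. The direct image of $\Lambda_{V'}$ under
the finite map $\widehat\Omega\to\Omega$ is therefore a direct summand of the
sum of the sheaves (\ref{cut}). Hence $\Lambda_{V'}\in\DD(n,k)$ on
$\widehat\Omega$.
\end{proof}

\section{The scaling flow}\label{cycles}

A nonreduced cycle is the image of covers of arbitrarily large genus. We will
show that the contributions of these covers cancel, in the following sense.

\begin{pr}\label{transfer}
Let $T\subset\Ch_\beta(X)$ be Zariski open. If $H^i_c(\M_\chi|_T,\Lambda)=0$
for all $\chi$ and all $i\leq k$, then $H^i_c(T,\Lambda)=0$ for all $i\leq k$.
\end{pr}

\noindent
Theorem \ref{van} is an immediate consequence of Propositions \ref{vanmaps}
and \ref{transfer}.

Fix a very ample bundle $\OO(1)$ on $X$, of degree $d$ on $\beta$. Let $L_N$
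be the total space of $\OO(N)$. Let $W_N$ be the variety of {\em reduced}
compact $1$-cycles on $L_N$ whose push-forward to $X$ has class $\beta$, and
let
$$\pi:W_N\to\Ch_\beta(X)$$
be the push-forward. Let $W_N^\chi$ be the locus of cycles whose normalization
has holomorphic Euler characteristic $\chi$. Always $\chi\leq d$.

Suppose a stable map to $L_N$ with $\chi(\OO_C)=\chi$ has a reduced cycle.
Normalizing $C$ and discarding the contracted components does not decrease
$\chi(\OO)$. By stability, it strictly increases $\chi(\OO)$ unless $C$ is
nonsingular. Since cycle maps are proper, the union $W_N^{\geq\chi}$ of the
$W_N^{\chi'}$ with $\chi'\geq\chi$ is closed in $W_N$.

\begin{lm}\label{flow}
Fix $\chi$ and $l$. For all sufficiently large $N$ and every locally closed
subvariety $B\subset\Ch_\beta(X)$, there is a natural map of complexes on $B$,
$$Rc_!\Lambda_{\M_\chi|_B}\to R\pi_*\Lambda_{W^\chi_N|_B},$$
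with cone in $D^{\geq l}$. Here $\Lambda_{W_N^\chi|_B}$ is regarded as a sheaf
on $W_N|_B$.
\end{lm}

\begin{proof}
We work over $B$. The stack $\mathcal V$ of stable maps to $L_N$ has a
projection $p:\mathcal V\to\ov\M_\chi$ with fibers $H^0(C,f^*\OO(N))$. Let
$\mathcal E=\Lambda_{\M_\chi}$, a sheaf on $\ov\M_\chi$. Scaling by $t\to0$
contracts $\mathcal V$ fiberwise onto the zero section. Hence
$$\mathcal E\cong Rp_*p^*\mathcal E.$$
Locally, $\mathcal V$ is cut out by some number $a$ of equations in a vector
bundle of rank $Nd+\chi+a$. By property (a) of Section \ref{depth},
$p^*\mathcal E\in P^{\geq Nd+\chi}$.

Let $\mathcal N\subset\mathcal V$ be the closed locus of nonreduced cycles.
A section $\sigma$ lies in $\mathcal N$ exactly when $\sigma(q)=\sigma(q')$
along some nondiagonal $1$-dimensional component of $C'\times_XC'$, where $C'$
is the noncontracted part of $C$. Fix $s$. For $N$ large, uniformly in $f$,
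sections of $f^*\OO(N)$ take arbitrary values at any $2s$ points of $C'$ which
are not nodes of $C$. To see this, use sections on the normalization of $C'$
vanishing over the nodes; the genera and the number of nodes are bounded. Thus
the fibers of $\mathcal N$ have codimension at least $s$ in those of $p$. As
$h^0(C,f^*\OO(N))\leq Nd+d$, we find
$$\dim\mathcal N\leq\dim\ov\M_\chi+Nd+d-s.$$

The local cohomology of $p^*\mathcal E$ along $\mathcal N$ lies in degrees at
least $Nd+\chi-\dim\mathcal N$, which tends to infinity with $N$. So the cone
of
$$\mathcal E\to
R(p|_{\mathcal V\setminus\mathcal N})_*\,p^*\mathcal E$$
lies in $D^{\geq l}$ for large $N$. The cycle map
$\mathcal V\setminus\mathcal N\to W_N$ is proper. The inverse image of
$W_N^\chi$ is exactly the locus of nonsingular domains, which maps bijectively
to $W_N^\chi$ and has trivial automorphism groups. The direct image of
$p^*\mathcal E$ on $W_N$ is therefore $\Lambda_{W_N^\chi}$. Applying $Rc_*$
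completes the proof.
\end{proof}

Let $K_N^\chi=R\pi_*\Lambda_{W_N^{\geq\chi}}$. The maps of Lemma \ref{flow} are
compatible with restricting $B$. For $B=\{Z\}$, they are also compatible with
multiplication by a section of $\OO(N'-N)$ which vanishes on no component of
the cycle $Z$. Filter $\Lambda_{W_N^{\geq\chi}}$ by the sheaves
$\Lambda_{W_N^{\chi'}}$, and recall that $Rc_!$ commutes with base change.
Under the hypothesis of Proposition \ref{transfer}, we obtain the following
statements for fixed $\chi$, all large $N$, all $Z$, and all $i\leq k$:
\begin{enumerate}
\item[(A)] $H^i_c(T,K_N^\chi)=0$.
\item[(B)] The stalk $\mathcal H^i(K^\chi_N)_Z$ is
$H^i(W_N^{\geq\chi}|_Z,\Lambda)$.
\item[(C)] For $N'\geq N$, multiplication by a section as above induces an
isomorphism
$H^i(W_{N'}^{\geq\chi}|_Z,\Lambda)\to H^i(W_N^{\geq\chi}|_Z,\Lambda)$.
\end{enumerate}

\begin{lm}\label{acyclic}
For all large $N$ and all $Z\in\Ch_\beta(X)$, the fiber $W_N|_Z$ is
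$k$-connected.
\end{lm}

\begin{proof}
Write $Z=\sum e_iZ_i$, and let $\widetilde Z_i$ be the normalization of $Z_i$.
An effective compact cycle on $L_N$ over $e_iZ_i$ is given by a monic
polynomial of degree $e_i$ with coefficients in
$$\bigoplus_{a=1}^{e_i}H^0(\widetilde Z_i,\OO(aN)).$$
This identifies the space of all effective compact cycles over $Z$ with a
vector space. The bijection is continuous, and is proper since bounded roots
have bounded symmetric functions. So it is a homeomorphism.

The cycle is nonreduced when one of the polynomials factors as $G_1^2G_2$ with
$G_1,G_2$ monic and $\deg G_1>0$. By Riemann--Roch, this locus has codimension
at least $N$ minus a constant depending only on $d$ and the genera of the
$\widetilde Z_i$. These genera are bounded, so the Lemma follows by general
position.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Each cycle $Z$ is the image of a disjoint union of copies of the
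$\widetilde Z_i$. Hence there is a $\chi_0$ such that $W_N^{\geq\chi_0}|_Z$ is
nonempty for all $N\geq1$ and all $Z$. Given $\chi_j$, choose $N_j$ so that
(A), (B), (C) for $\chi_j$, and Lemma \ref{acyclic}, hold for all $N\geq N_j$.
Then choose $\chi_{j+1}\leq\chi_j$ with
$$W_{N_j}=W_{N_j}^{\geq\chi_{j+1}}.$$
Finally, fix $N\geq N_0,\ldots,N_{k+1}$.

The composition
$$W_{N_j}^{\geq\chi_j}|_Z\to W_N^{\geq\chi_j}|_Z\subset
W_N^{\geq\chi_{j+1}}|_Z$$
factors through the $k$-connected space $W_{N_j}|_Z$. By (C), the inclusion on
the right induces zero on reduced cohomology in degrees at most $k$.

Let $G_j$ be the cone of $\Lambda_T\to K_N^{\chi_j}|_T$. By (B),
$G_j\in D^{\geq0}$, and the restriction map $G_{j+1}\to G_j$ is zero on
cohomology sheaves in degrees at most $k$. For $i\leq k$, the canonical
truncations filter $H_c^{i-1}(T,G_j)$ in at most $k$ steps, and each
restriction map lowers the filtration. So
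$$H^{i-1}_c(T,G_{k+1})\to H_c^{i-1}(T,G_0)$$
is zero. By (A), this map is the identity of $H^i_c(T,\Lambda)$.
\end{proof}

\section{Connectedness}

We begin with a variant of Diaz's argument [D] for complete subvarieties of
the moduli space of curves.

\begin{lm}\label{diaz}
Let $S\subset X$ be an ample effective divisor. Let $B$ be an irreducible
projective variety carrying a family of maps of class $\beta$ from nonsingular
connected curves of genus $g\geq1$. Assume the cycle map $B\to\Ch_\beta(X)$ is
finite, and no curve of the family is mapped into $S$. Then
$\dim B\leq S\cdot\beta-1$.
\end{lm}

\begin{proof}
Let $n\geq1$ be the number of distinct points of $f^*S$ on a general curve of
the family. We prove $\dim B\leq n-1$ by induction on $\dim B$. After a finite
surjective base change with normal source, $f^*S=\sum m_j\sigma_j$ for
distinct sections $\sigma_1,\ldots,\sigma_n$. If two sections meet, they do so
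over a divisor of $B$, along which there are at most $n-1$ distinct points.
Induction then applies.

Suppose the sections are disjoint and $\dim B>0$. Restrict the family to the
normalization of a curve in $B$. Since $g\geq1$, we have $\sigma_j^2\leq0$.
Therefore
$$(f^*S)^2=\sum m_j^2\sigma_j^2\leq0.$$
As $S$ is ample, the total space is mapped onto a curve in $X$. This
contradicts the finiteness of the cycle map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat}]
We say that one cycle deforms to another if they lie in the same connected
component of the Chow variety. It suffices to treat an irreducible curve $Z$.
We use induction on the pair $(-K_X\cdot Z,\,g)$, ordered lexicographically,
where $g$ is the geometric genus. If $g=0$, the claim is Mori's bend and break
[Ko, II.5]. Assume $g\geq1$.

Let $B$ be an irreducible component of the projective moduli space
$\ov M_g(X,[Z])$ of connected stable maps which contains the normalization of
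$Z$. Since $X$ is a threefold, deformation theory gives
$$\dim B\geq-K_X\cdot Z.$$
Suppose $B$ contains a map with singular domain, or a multiple cover. Then $Z$
deforms to a sum of curves of smaller degree or to a curve of smaller genus,
and induction applies. We may therefore assume all the maps in $B$ are
birational with nonsingular domain. The cycle map is then injective on $B$.

By Shokurov's Theorem [Sh], there is a nonsingular K3 surface
$S\in|-K_X|$. Apply Lemma \ref{diaz} to a finite cover of $B$ carrying a
family. Since $\dim B\geq S\cdot Z$, some curve $Z'$ of the family lies in
$S$. Every nonzero effective divisor on a projective K3 surface is linearly
equivalent to a sum of rational curves (Bogomolov--Mumford, see [LL]). So
$Z'$, and hence $Z$, deforms to such a sum. The case $g=0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By a line we mean a rational curve of $H$-degree $1$. The only other rational
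curves which can occur in Theorem \ref{rat} have $H$-degree $2$, with
$\iota=2$. If such a curve does not deform to a sum of lines, it belongs to an
unsplit family of anticanonical degree $4$. The members of the family through
a point then cover $X$ by [Ko, IV.2.6]. A variety with an unsplit family of
rational curves joining two general points is a projective space [CMS], a
contradiction. Thus every cycle deforms to a sum of lines.

It remains to see that the proper space $\ov M_0(X,1)$ of lines is connected.
For the quadric, it is $\PP^3$. It is irreducible for $V_3$, $V_4$, $V_5$, see
[KPS], and for a general $V_2$ or $V_1$, see [W] and [Ti].

For an arbitrary $V_1$ or $V_2$, every component of the space of lines has the
expected dimension $2$. Indeed, either its general member is free, or its
members sweep out a surface and only finitely many pass through two points. By
[Ko, II.1.7], all the lines therefore deform with $X$. The $V_1$ and the $V_2$
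each form an irreducible family, so connectedness follows from the general
case by specialization.
\end{proof}

\section{Stability}

Let $X$ be as in Theorem \ref{main}.

\begin{lm}\label{surface}
There is a singular surface $S\in|H|$ with only Du Val singularities.
\end{lm}

\begin{proof}
We first check that all members of a general pencil in $|H|$ have at worst Du
Val singularities. If $H$ is very ample, the pencil is Lefschetz. For $V_2$,
it is induced by a Lefschetz pencil on the branch quartic.

The threefold $V_1\subset\PP(1,1,1,2,3)$ has an equation
$w^2=z^3+f_4z+f_6$, and the members of $|H|$ lie over the lines of $\PP^2$.
Such a surface is Du Val unless the line lies in the discriminant, or the
restrictions of $f_4$ and $f_6$ vanish at a common point to orders at least
$4$ and $6$. Since $X$ is nonsingular, $df_6\neq0$ wherever $f_4=f_6=0$. The
exceptional lines are thus components of the discriminant, or components or
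inflectional tangents of $\{f_6=0\}$. There are finitely many of them.

If all members of the pencil were nonsingular, the monodromy on their second
cohomology would be trivial. By the invariant cycle theorem, this cohomology
would be spanned by $H$. But a nonsingular member is a quadric or a del Pezzo
surface of degree at most $5$, and has $b_2\geq2$.
\end{proof}

Fix such an $S$. It is a Du Val del Pezzo surface. Let
$$\mathcal A\subset\Ch=\coprod_{d\geq0}\Ch_d(X)$$
be the submonoid of cycles supported on $S$. The ring
$\mathcal R=H_0(\mathcal A,\Z)$ acts on the homology of $\mathcal A$ and of
$\Ch$ by addition of cycles.

\begin{lm}\label{noeth}
The ring $\mathcal R$ is Noetherian, and each $H_i(\mathcal A,\Z)$ is a
finitely generated $\mathcal R$-module.
\end{lm}

\begin{proof}
The minimal resolution of $S$ is a rational surface with big anticanonical
class, so its Cox ring is finitely generated [TVV]. Hence the monoid of
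effective Weil divisor classes $\alpha$ on $S$ is finitely generated. The
space $\mathcal A$ is the disjoint union of the projective spaces $|\alpha|$,
and $\mathcal R$ is the monoid ring. Adding a fixed divisor is a linear
embedding of linear systems. So $H_{2j}(\mathcal A,\Z)$ is isomorphic to the
ideal of $\mathcal R$ spanned by the classes with $\dim|\alpha|\geq j$. The
odd homology vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
All homology is taken with integer coefficients. Write $\Ch_e=\Ch_e(X)$, and
let $T_e\subset\Ch_e$ be the set of cycles with no component in $S$. A class
$\beta$ of degree $e$ satisfies $-(K_X+\frac32S)\cdot\beta\geq e/2$. Since
Theorem \ref{van} holds for all fields,
\begin{equation}\label{rel}
H_j(\Ch_e,\Ch_e\setminus T_e)=0\quad\text{for } j\leq i
\text{ and } e\geq6\cdot2^i.
\end{equation}

Let $\Ch^{\leq e}\subset\Ch$ be the closed set of cycles whose part outside
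$S$ has degree at most $e$. Addition is a relative homeomorphism
$$\mathcal A\times(\Ch_e,\Ch_e\setminus T_e)\to
(\Ch^{\leq e},\Ch^{\leq e-1}),$$
of compact triangulable pairs in each degree. By Lemma \ref{noeth} and the
K\"unneth formula, $H_i(\Ch^{\leq e},\Ch^{\leq e-1})$ is a finitely generated
$\mathcal R$-module. By (\ref{rel}), it vanishes for $e\geq6\cdot2^i$.
Therefore $H_i(\Ch)$ is finitely generated over $\mathcal R$.

By part (i), the action of $\mathcal R$ factors through $H_0(\Ch)=\Z[t]$,
where $t$ is the class of a line. On a finitely generated graded
$\Z[t]$-module, multiplication by $t$ is bijective in all large degrees. This
proves stability.

The stable groups are the homology groups of
$\Ch_\infty=\varinjlim\Ch_d$. This space is a connected abelian monoid, hence
weakly equivalent to a product of Eilenberg--MacLane spaces [DT]. For
$j\geq1$, the group $\pi_j(\Ch_\infty)$ is the Lawson homology group
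$L_1H_{j+2}(X)$, see [F] and [LF]. For a rationally connected nonsingular
projective threefold, Voineagu [V] proves
$$L_1H_{j+2}(X)\cong H_{j+2}(X,\Z)\quad\text{for } j\geq1.$$
In our case, $H_3(X,\Z)=\pi_1(J(X))$ is torsion free,
$H_4(X,\Z)\cong H_6(X,\Z)\cong\Z$, and $H_5(X,\Z)=0$. Thus $\Ch_\infty$ is
weakly equivalent to $J(X)\times K(\Z,2)\times K(\Z,4)$.
\end{proof}

\end{document}
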